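\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ncm}{\newcommand}
\ncm{\Inn}{{\rm Inn}} \ncm{\Ap}{\overline{\rm Inn}} \ncm{\AI}{{\rm AInn}}
\ncm{\Aut}{{\rm Aut}} \ncm{\Hom}{{\rm Hom}} \ncm{\Ad}{{\rm Ad}}
\ncm{\id}{{\rm id}} \ncm{\Tr}{{\rm Tr}} \ncm{\op}{{\rm op}}
\ncm{\cstar}{$C^{*}$-algebra} \ncm{\cstars}{$C^{*}$-algebras}
\ncm{\eps}{\epsilon} \ncm{\om}{\omega} \ncm{\ol}{\overline}
\ncm{\lan}{\langle} \ncm{\ran}{\rangle}
\ncm{\U}{{\mathcal{U}}} \ncm{\F}{{\mathcal{F}}} \ncm{\G}{{\mathcal{G}}}
\ncm{\Hil}{{\mathcal{H}}} \ncm{\K}{{\mathcal{K}}} \ncm{\B}{{\mathcal{B}}}
\ncm{\V}{{\mathcal{V}}} \ncm{\W}{{\mathcal{W}}} \ncm{\calO}{{\mathcal{O}}}
\ncm{\N}{{\bf N}} \ncm{\C}{{\bf C}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newtheorem{definition}[theo]{Definition}
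\newtheorem{property}[theo]{Property}
\newenvironment{rem}{\begin{remark} \rm}{\end{remark}}
\newenvironment{pf}{{\it Proof.}}{\hfill$\square$\vspace{3mm}}

\title{Homogeneity of factor states for separable \cstars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the representations of an arbitrary separable \cstar\ $A$
on separable Hilbert spaces, up to quasi-equivalence and the action of
the asymptotically inner automorphisms. Each representation is the sum
of a rigid part, which no approximately inner automorphism can move,
and a stable part, whose orbit is determined by the von Neumann algebra
$M$ it generates and a $C^*$-seminorm on $A\odot M^{\op}$. Neither
nuclearity nor injectivity is assumed. For injective factors the
seminorm reduces to the kernel, and we recover the theorems of Powers,
of Kishimoto, Ozawa and Sakai, and of Giordano and Ng. For every other
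properly infinite factor the kernel is in general not enough.\\

\hfill Mathematics Subject Classification: 46L40, 46L30, 46L10
\end{abstract}

\section{Introduction}
Let $A$ be a separable \cstar\ and $\U(A)$ its unitary group (that of
$A+\C1$ when $A$ has no unit). We write $\Ap(A)$ for the group of
approximately inner automorphisms, the closure of $\Inn(A)$ under
pointwise norm convergence. Its subgroup $\AI(A)$ of asymptotically
inner automorphisms consists of those of the form
$\lim_{t\to\infty}\Ad\,w_t$, with $(w_t)$ a continuous path in $\U(A)$.
Representations will be non-degenerate and, outside Section 2, will act
on separable Hilbert spaces. We write $\pi_1\sim\pi_2$ when they are
quasi-equivalent, i.e., when $\pi_2=\theta\pi_1$ for an isomorphism
$\theta$ of $\pi_1(A)''$ onto $\pi_2(A)''$. Automorphisms act on the
quasi-equivalence classes by $\pi\mapsto\pi\alpha$, and the homogeneity
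problem asks for the orbits.

Powers \cite{Pow} solved this problem for UHF algebras: two factor
representations lie in one orbit exactly when they generate isomorphic
factors. The case of irreducible representations, that is, of pure
states, was extended to AF algebras by Bratteli \cite{Br}, to a large
class of nuclear \cstars\ by Futamura, Kataoka and Kishimoto \cite{FKK},
and to all separable \cstars\ by Kishimoto, Ozawa and Sakai \cite{KOS};
there the kernel is the only invariant. The type III case was proved for
a class of simple nuclear \cstars\ in \cite{FKK2}, and for all simple
separable nuclear \cstars\ by Giordano and Ng \cite{GN}. In each of
these results the generated factor is injective. To our knowledge no
classification was known without this restriction.

The purpose of this paper is to determine the orbits of $\AI(A)$ for all
separable \cstars\ and all representations. Two notions enter the
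answer. We call $\pi$ {\em stable} if $\pi\oplus\pi$ can be approximated
by compressions of $\pi$ with coefficients in $M=\pi(A)''$, and
{\em rigid} if it has no non-zero stable central summand. Every
representation is canonically the sum of a rigid part and a stable part.
Next, if $J$ is the modular conjugation in the standard form of $M$, we
have the $C^*$-seminorm
$$
\Big\|\sum_ia_i\otimes m_i\Big\|_{\pi}=\Big\|\sum_i\pi(a_i)Jm_i^*J\Big\|
$$
on the algebraic tensor product $A\odot M^{\op}$. Our main result,
Theorem \ref{main}, reads as follows. {\em There is an $\alpha\in\AI(A)$
with $\pi_1\alpha\sim\pi_2$ if and only if the rigid parts of $\pi_1$ and
$\pi_2$ are quasi-equivalent and the von Neumann algebras generated by
their stable parts are isomorphic by an isomorphism preserving these
seminorms.} The group $\Ap(A)$ has the same orbits. Automorphisms which
are not approximately inner may identify some of these orbits; we do not
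study them here.

In Section 2 we prove a local transitivity property for all \cstars. It
takes the place of the amenability argument of \cite{KOS} and is what
allows us to leave the injective case. In Section 3 we combine it with
the intertwining method of \cite{FKK} to show that two approximately
unitarily equivalent homomorphisms with dense range in a von Neumann
algebra differ by an asymptotically inner automorphism and a unitary.

Section 4 contains a dichotomy: a rigid representation is fixed by
$\Ap(A)$, while the orbit of any other one contains a continuum of
classes. The classification is completed in Section 5. One consequence
is that every approximately inner automorphism of $\pi(A)''$ is induced,
up to an inner one, by an asymptotically inner automorphism of $A$.

In Section 6 we work out the invariants for injective factors. In
Section 7 we show that they are really needed in general. Every properly
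infinite factor is generated by a stable representation; among these
factors the injective ones are exactly those for which the kernel always
suffices; and a simple \cstar\ may have disjoint rigid representations
generating the same type III factor.

\section{Almost central unitaries}
In this section \cstars, inclusions and representations are unital, and
nothing is assumed to be separable. We consider the following property
of a \cstar\ $A$.

\begin{property}\label{P}
Given a finite set $\F\subset A$ and $\eps>0$, one can find a finite set
$\G\subset A$ and $\delta>0$ for which the following holds. Let $B$ be a
\cstar\ containing $A$, let $\pi$ be a representation of $B$, and let
$\zeta$ be a unit vector in its space. If $x\in\pi(B)''$ is a
contraction with
$$
\|x\zeta\|>1-\delta,\qquad \|[x,\pi(a)]\zeta\|<\delta,\ \ a\in\G,
$$
then there is a self-adjoint $k\in B$ with
$$
\|\pi(e^{ik})\zeta-x\zeta\|<\eps,\qquad \|[k,a]\|<\eps,\ \ a\in\F.
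$$
\end{property}

Thus commutation on a single vector is traded for commutation in norm.
Note that $\|[e^{itk},a]\|\leq\|[k,a]\|$ for $t\in[0,1]$, so the whole
path $(e^{itk})$ almost commutes with $\F$. We need two lemmas, both of
a familiar kind.

\begin{lem}\label{unit}
Let $x$ be a contraction in a von Neumann algebra $N$, let $\zeta$ be a
unit vector, and let $\eps>0$. Then some unitary $u\in N$ satisfies
$$
\|u\zeta-x\zeta\|<(1-\|x\zeta\|^2)^{1/2}+\eps.
$$
\end{lem}
\begin{pf}
Let $x=v|x|$ be the polar decomposition and $q=v^*v$. We claim that there
are projections $q_m\nearrow q$ such that each $vq_m$ extends to a
unitary $u_m\in N$. Cutting by a central projection, we may assume that
$q$ is finite or properly infinite. If $q$ is finite, then $1-q$ is
equivalent to $1-vv^*$, and we take $q_m=q$. If $q$ is properly infinite,
write it as the sum of a sequence of projections equivalent to $q$, and
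let $q_m$ be the partial sums. Then $q-q_m$ is equivalent to $q$, so both
$$
1-q_m=(1-q)+(q-q_m),\qquad 1-vq_mv^*=(1-vv^*)+v(q-q_m)v^*
$$
are equivalent to $1$. This proves the claim.

Since $|x|\zeta$ is in the range of $q$, we have $u_m|x|\zeta\to x\zeta$.
Since $(1-t)^2\leq1-t^2$ on $[0,1]$, we have
$\|\zeta-|x|\zeta\|^2\leq1-\|x\zeta\|^2$. Hence $u=u_m$ will do for large
$m$.
\end{pf}

\begin{lem}\label{conv}
Let $\sigma$ be a representation of a \cstar\ $B$, let $\F\subset B$ be
finite, and let $h\in\sigma(B)''$ be self-adjoint and commute with
$\sigma(\F)$. For any vector $\zeta$ and $\eps>0$ there is a self-adjoint
$k\in B$ such that $\|\sigma(e^{ik})\zeta-e^{ih}\zeta\|<\eps$ and
$\|[k,a]\|<\eps$ for $a\in\F$.
\end{lem}
\begin{pf}
Identify $\sigma(B)''$ with a direct summand of $B^{**}$. Then $h$
commutes with $\F$ in $B^{**}$. By Kaplansky's density theorem there is a
bounded net $(k_\lambda)$ of self-adjoint elements of $B$ converging
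$\sigma$-strongly to $h$ in $B^{**}$. For $a\in\F$ the commutators
$[k_\lambda,a]$ converge to zero in the weak topology of the Banach space
$B$. By the Hahn--Banach theorem, after passing to convex combinations of
tails of the net, we may assume that they converge to zero in norm. We
still have $\sigma(k_\lambda)\to h$ strongly, and hence
$\sigma(e^{ik_\lambda})\to e^{ih}$ strongly.
\end{pf}

\begin{theo}\label{local}
Every unital \cstar\ has Property \ref{P}.
\end{theo}
\begin{pf}
Suppose that the property fails for $(\F,\eps)$. Since $B$ is arbitrary,
we may replace $A$ by the \cstar\ generated by $\F$ and $1$; let $(a_m)$
be a dense sequence in it. For each $n$ choose a counterexample
$(B_n,\pi_n,\zeta_n,x_n)$ for $\G=\{a_1,\ldots,a_n\}$ and $\delta=1/n$.

Let $\Hil$ be the ultraproduct of the representation spaces along a free
ultrafilter on $\N$. The \cstar\ $B=\prod_nB_n$ contains $A$ diagonally
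and has a natural representation $\sigma$ on $\Hil$. Put $L=\sigma(B)''$.
The sequences $(\zeta_n)$ and $(x_n)$ define a unit vector $\zeta$ and a
contraction $x$ on $\Hil$, and
$$
\|x\zeta\|=1,\qquad x\sigma(a)\zeta=\sigma(a)x\zeta,\ \ a\in A.
$$
Given finitely many vectors of $\Hil$, Kaplansky's theorem applied in
each coordinate yields a contraction $b\in B$ such that $\sigma(b)$
agrees with $x$ on these vectors. Hence $x\in L$.

Let $q$ be the projection onto the closed linear span of
$L'\sigma(A)\zeta$. This subspace is invariant under $L'$ and
$\sigma(A)$, so $q$ belongs to the von Neumann algebra
$N=L\cap\sigma(A)'$. For $y\in L'$ and $a,b\in A$ we have
$$
x\sigma(a)\,y\sigma(b)\zeta=y\sigma(ab)x\zeta=\sigma(a)x\,y\sigma(b)\zeta.
$$
Thus $xq\in N$, and $xq\zeta=x\zeta$ is a unit vector. By Lemma
\ref{unit} there is a unitary of $N$, which we write as $e^{ih}$ with
$h=h^*\in N$, such that $\|e^{ih}\zeta-x\zeta\|<\eps/2$. By Lemma
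\ref{conv} there is a self-adjoint $k=(k_n)\in B$ with
$\|\sigma(e^{ik})\zeta-x\zeta\|<\eps$ and $\|[k,a]\|<\eps$ for $a\in\F$.
Then for some $n$ the element $k_n$ satisfies the conclusion of Property
\ref{P} for $(B_n,\pi_n,\zeta_n,x_n)$, a contradiction.
\end{pf}

\begin{rem}
The convexity argument of Lemma \ref{conv} goes back at least to
\cite{AP}. Related arguments are used to lift central sequences in
\cite{KR,AK}, and to study relative commutants in ultrapowers in
\cite{Far}. What matters for us is that $\pi(B)''$ is arbitrary and that
$x\zeta$ may be far from $\zeta$.

The theorem also shows that every \cstar\ has Property 2.9 of
\cite{FKK}. Indeed, let $\pi$ be irreducible, and let $\zeta,\eta$ be
unit vectors whose states are sufficiently close on the products $b^*a$
with $a,b\in\G\cup\{1\}$. By 3.3 of \cite{FKK} there is a unitary $x$
such that $x\pi(a)\zeta$ is close to $\pi(a)\eta$ for all these $a$.
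Then Property \ref{P} applies to $x$, and the path $(e^{itk})$ needs
only a small correction by Kadison's transitivity.
\end{rem}

\section{Approximate unitary equivalence}
From now on $A$ is separable and unital. The non-unital case reduces to
this one, since a non-degenerate representation extends to $A+\C1$, and
the extension generates the same von Neumann algebra. Its kernel and its
seminorm are determined by those on $A$, as one sees by multiplying by
an approximate identity.

By $M$ we denote a von Neumann algebra with separable predual, acting in
standard form \cite{Haa} on $\Hil$, with modular conjugation $J$ and a
cyclic and separating unit vector $\xi$ in the positive cone. On bounded
subsets of $M$ the strong topology is given by the norm $\|x\xi\|$. Let
$\Hom(A,M)$ be the Polish space of unital $*$-homomorphisms, with the
topology of pointwise strong convergence. We call $\pi\in\Hom(A,M)$
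{\em generating} if $\pi(A)''=M$.

Let $\pi\in\Hom(A,M_k(M))$ and $\rho\in\Hom(A,M_l(M))$. A {\em
compression} of $\pi$ is a map $x^*\pi(\cdot)x$, where $x$ is a
$k\times l$ matrix over $M$ with $\|x\|\leq1$. We write $\rho\prec\pi$ if
$\rho$ is a pointwise $\sigma$-weak limit of compressions of $\pi$, and
$\rho\approx\pi$ if also $\pi\prec\rho$. By separability it is enough to
use sequences.

If $\rho\prec\pi$, then any limit of compressions of $\rho$ is a limit of
compressions of $\pi$; in particular $\prec$ is transitive. The relation
is preserved by direct sums and by cutting with a central projection of
$M$. Conversely, if $z_j\rho\prec z_j\pi$ for central projections $z_j$
with sum $1$, then $\rho\prec\pi$. Finally, if
$x_n^*\pi(\cdot)x_n\to\rho$, then by expanding the squares of the norms
we get
\begin{equation}\label{int}
\|x_n\eta\|\to\|\eta\|,\qquad \|(\pi(a)x_n-x_n\rho(a))\eta\|\to0
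\end{equation}
for every vector $\eta$ and $a\in A$.

\begin{lem}\label{orbit}
Let $\pi,\rho\in\Hom(A,M)$. If $x_n\in M$ are contractions with
$x_n^*\pi(\cdot)x_n\to\rho$, then there are $u_n\in\U(M)$ such that
$u_n-x_n\to0$ strongly and $\Ad\,u_n^*\,\pi\to\rho$ in $\Hom(A,M)$.
Hence $\rho\prec\pi$ if and only if $\rho$ is in the closure of the
unitary orbit of $\pi$. Moreover $\pi\alpha\approx\pi$ for all
$\alpha\in\Ap(A)$.
\end{lem}
\begin{pf}
Since $\|x_n\xi\|\to1$, Lemma \ref{unit} gives unitaries with
$\|(u_n-x_n)\xi\|\to0$, so that $u_n-x_n\to0$ strongly. Then (\ref{int})
holds for $u_n$, which says that $u_n^*\pi(a)u_n\to\rho(a)$ strongly.
If $\alpha=\lim\Ad\,w_n$, then $\pi\alpha=\lim\Ad\,\pi(w_n)\,\pi$, so
$\pi\alpha\prec\pi$. Likewise $\pi=(\pi\alpha)\alpha^{-1}\prec\pi\alpha$.
\end{pf}

The next lemma is the induction step for the theorem below.

\begin{lem}\label{step}
Let $\pi\in\Hom(A,M)$ be generating, $\F\subset A$ a finite set,
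$\eps>0$, and $\calO$ a strong neighborhood of $1$ in $\U(M)$. Then $\pi$
has an open neighborhood $\V$ with the following property. If $\rho\in\V$
satisfies $\rho\prec\pi$ and $\W$ is any neighborhood of $\rho$, then
there are $r\in\calO$ and $k=k^*\in A$ such that
$$
\Ad\,r\circ\pi\circ\Ad\,e^{ik}\in\W,\qquad \|[k,a]\|<\eps,\ \ a\in\F.
$$
\end{lem}
\begin{pf}
Decreasing $\eps$, we may assume that $\calO$ contains every unitary $r$
with $\|r\xi-\xi\|<\eps$. Take $(\G,\delta)$ from Property \ref{P}, and
let $\V$ be the set of $\rho$ with $\|(\rho(a)-\pi(a))\xi\|<\delta$ for
$a\in\G$.

Given $\rho$ and $\W$, Lemma \ref{orbit} provides $v\in\U(M)$ with
$\Ad\,v\,\pi\in\V\cap\W$. For $a\in\G$ we have
$$
\|[v^*,\pi(a)]\xi\|=\|(\pi(a)-v\pi(a)v^*)\xi\|<\delta.
$$
Hence there is a self-adjoint $k\in A$ with $\|[k,a]\|<\eps$ for $a\in\F$
and $\|\pi(e^{-ik})\xi-v^*\xi\|<\eps$. Then $r=v\pi(e^{-ik})$ belongs to
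$\calO$, and $\Ad\,r\circ\pi\circ\Ad\,e^{ik}=\Ad\,v\,\pi\in\W$.
\end{pf}

\begin{theo}\label{inter}
For generating $\pi,\rho\in\Hom(A,M)$ the following are equivalent:
\begin{enumerate}
\item $\pi\approx\rho$.
\item $\rho=\Ad\,u\circ\pi\circ\alpha$ for some $u\in\U(M)$ and
$\alpha\in\AI(A)$.
\item $\rho=\Ad\,u\circ\pi\circ\alpha$ for some $u\in\U(M)$ and
$\alpha\in\Ap(A)$.
\end{enumerate}
\end{theo}
\begin{pf}
Clearly (2) implies (3), and (3) implies (1) by Lemma \ref{orbit}. Assume
(1). We follow the scheme of 2.5 and 2.8 of \cite{FKK}, carrying along a
second sequence of unitaries which lie in $M$.

Fix a dense sequence $(a_j)$ in $A$ and a compatible metric on
$\Hom(A,M)$. We shall construct $R_n\in\U(M)$ and $W_n\in\U(A)$ for
$n\geq0$, and put
$$
\sigma_n=\left\{\begin{array}{ll}
\Ad\,R_n\circ\rho\circ\Ad\,W_n,& n\ \mbox{even},\\
\Ad\,R_n\circ\pi\circ\Ad\,W_n,& n\ \mbox{odd}.
\end{array}\right.
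$$
Each $\sigma_n$ is unitarily conjugate to $\rho$ or $\pi$, so it is
generating and $\sigma_n\approx\sigma_m$ for all $m$. Once $R_n$ and
$W_n$ are chosen, let
\begin{eqnarray*}
\F_n&=&\{a_j,\ W_n^*a_jW_n\ |\ j\leq n\},\\
\calO_n&=&\{r\in\U(M)\ |\ \|(r-1)\xi\|<2^{-n},\ \|(r-1)R_n\xi\|<2^{-n}\}.
\end{eqnarray*}
Let $\V_n$ be an open neighborhood of $\sigma_n$ as in Lemma \ref{step}
for $(\F_n,2^{-n},\calO_n)$, shrunk to have diameter less than $2^{-n}$.
We shall arrange that $\sigma_{n+1}\in\V_n$ for all $n$.

Start with $R_0=1$ and $W_0=W_1=1$, and use $\rho\prec\pi$ to choose
$R_1$ with $\sigma_1\in\V_0$. Suppose that $\sigma_{n+1}\in\V_n$ has been
constructed. Lemma \ref{step}, with $\W=\V_{n+1}$, gives
$r_n\in\calO_n$ and $k_n=k_n^*\in A$ such that
$$
\Ad\,r_n\circ\sigma_n\circ\Ad\,e^{ik_n}\in\V_{n+1},\qquad
\|[k_n,a]\|<2^{-n},\ \ a\in\F_n.
$$
We set $R_{n+2}=r_nR_n$ and $W_{n+2}=W_ne^{ik_n}$. Then
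$\sigma_{n+2}\in\V_{n+1}$.

For $j\leq n$ and $t\in[0,1]$, the choice of $\F_n$ gives
\begin{eqnarray*}
\|\Ad(W_ne^{itk_n})(a_j)-\Ad\,W_n(a_j)\|&<&2^{-n},\\
\|\Ad(W_ne^{itk_n})^*(a_j)-\Ad\,W_n^*(a_j)\|&<&2^{-n}.
\end{eqnarray*}
Join the paths $(W_ne^{itk_n})$ for even $n$ into one path. Along it the
inner automorphisms and their inverses converge pointwise, so the limit
is an automorphism $\beta\in\AI(A)$. In the same way the odd indices give
$\gamma\in\AI(A)$. By the choice of $\calO_n$,
$$
\|(R_{n+2}-R_n)\xi\|<2^{-n},\qquad \|(R_{n+2}^*-R_n^*)\xi\|<2^{-n}.
$$
Hence $(R_{2m})$ and $(R_{2m+1})$ converge $*$-strongly to unitaries $R$
and $R'$.

It follows that $\sigma_{2m}\to\Ad\,R\circ\rho\circ\beta$ and
$\sigma_{2m+1}\to\Ad\,R'\circ\pi\circ\gamma$. The two limits coincide
because $\sigma_n,\sigma_{n+1}\in\V_n$. Thus (2) holds with $u=R^*R'$ and
$\alpha=\gamma\beta^{-1}$.
\end{pf}

\section{Stable and rigid representations}

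\begin{definition}\label{def}
A homomorphism $\pi\in\Hom(A,M)$ is stable if $\pi\oplus\pi\prec\pi$. It
is rigid if $z\pi\in\Hom(A,zM)$ is not stable for any non-zero central
projection $z$ of $M$. For a representation $\pi$ these terms refer to
$M=\pi(A)''$.
\end{definition}

Explicitly, $\pi$ is stable if there are $s_n,t_n\in M$ with
$s_ns_n^*+t_nt_n^*\leq1$ such that the rows $x_n=(s_n,t_n)$ satisfy
$x_n^*\pi(a)x_n\to\pi(a)\oplus\pi(a)$. In that case the $k$-fold sum
$\pi^{\oplus k}$ satisfies $\pi^{\oplus k}\prec\pi$ for all $k$.
Stability is preserved by $\approx$ and by isomorphisms of $M$.

Take a maximal orthogonal family of non-zero central projections $z_j$
with $z_j\pi$ stable, and let $z=\sum_jz_j$. Then $\pi^s=z\pi$ is stable
and $\pi^r=(1-z)\pi$ is rigid, and $z$ is the largest central projection
with $z\pi$ stable. We call $\pi^s$ and $\pi^r$ the {\em stable part} and
the {\em rigid part} of $\pi$. A factor representation is either stable
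or rigid.

Below we use the same symbol for a homomorphism and its normal extension
to $A^{**}$.

\begin{lem}\label{disj}
Let $\pi,\sigma\in\Hom(A,M)$ with $\sigma\prec\pi$. Suppose that
$\pi(c)=1$ and $\sigma(c)=0$ for some projection $c\in A^{**}$. Then
$\pi\oplus\sigma\prec\pi$.
\end{lem}
\begin{pf}
Choose contractions $x_n\in M$ with $x_n^*\pi(\cdot)x_n\to\sigma$. We may
assume that $x_n$ converges $\sigma$-weakly, say to $x$. Let $f\in A$
with $0\leq f\leq1$, and put $g=f^{1/2}$ and $h=(1-f)^{1/2}$. The rows
$(\pi(g),\pi(h)x_n)$ are contractions, and the corresponding compressions
of $\pi$ converge to the map
$$
a\mapsto\left(\begin{array}{cc}
\pi(gag)&\pi(gah)x\\ x^*\pi(hag)&\sigma(hah)\end{array}\right).
$$
Now let $f$ tend $\sigma$-strongly to $c$. Then $\pi(g)$ and $\sigma(h)$
tend strongly to $1$, and $\pi(h)$ tends strongly to $0$. Hence these
maps converge to $\pi\oplus\sigma$.
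\end{pf}

We give $\Aut(M)$ the topology of pointwise norm convergence on $M_*$,
which makes it a Polish group, and write $\Ap(M)$ for the closure of the
inner automorphisms. If $\pi$ is generating and $\pi\alpha\sim\pi$, we
denote by $\ol{\alpha}$ the automorphism of $M$ with
$\ol{\alpha}\pi=\pi\alpha$. A sequence $(w_n)$ in $A$ is {\em central} if
$\|[w_n,a]\|\to0$ for all $a\in A$.

\begin{theo}\label{dich}
For a generating $\pi\in\Hom(A,M)$ the following are equivalent:
\begin{enumerate}
\item $\pi$ is rigid.
\item $\pi\alpha\sim\pi$ for all $\alpha\in\Ap(A)$.
\item $\|\psi\circ\Ad\,\pi(w_n)-\psi\|\to0$ for every $\psi\in M_*$ and
every central sequence $(w_n)$ in $\U(A)$.
\end{enumerate}
If these conditions hold, $\alpha\mapsto\ol{\alpha}$ is a continuous
homomorphism of $\Ap(A)$ into $\Ap(M)$. If they fail, the representations
$\pi\alpha$ with $\alpha\in\AI(A)$ fall into a continuum of
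quasi-equivalence classes.
\end{theo}
\begin{pf}
Suppose (1). Let $\alpha\in\Ap(A)$ and $\sigma=\pi\alpha$, so that
$\sigma$ is generating and $\sigma\approx\pi$. Let $c\in A^{**}$ be the
central support of $\pi$. Then $z=\sigma(1-c)$ is a central projection of
$M$. Lemma \ref{disj} applies to $z\pi$ and $z\sigma$ in $\Hom(A,zM)$,
and gives
$$
z\pi\oplus z\pi\prec z\pi\oplus z\sigma\prec z\pi.
$$
Hence $z=0$, i.e., the central support of $\pi\alpha$ is dominated by
that of $\pi$. The same holds for $\alpha^{-1}$, so the two central
supports are equal. This is (2).

For a general $\pi$ let $S$ be the subgroup of the Polish group $\Ap(A)$
consisting of those $\alpha$ with $\pi\alpha\sim\pi$. It contains the
dense subgroup $\Inn(A)$. The map $\alpha\mapsto\pi\alpha$ into
$\Hom(A,M)$ is continuous, and the map $\theta\mapsto\theta\pi$ from
$\Aut(M)$ into $\Hom(A,M)$ is continuous and injective. By the
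Lusin--Souslin theorem (15.1 of \cite{Ke}), $S$ is a Borel set and
$\alpha\mapsto\ol{\alpha}$ is a Borel homomorphism on $S$.

Suppose (2). A Borel homomorphism between Polish groups is continuous
(9.10 of \cite{Ke}). Since $\Ad\,w$ is mapped to $\Ad\,\pi(w)$, the range
of our homomorphism is contained in $\Ap(M)$. Condition (3) follows,
because $\Ad\,w_n\to\id$ for a central sequence $(w_n)$.

Suppose (3), and assume that $z\pi$ is stable for some $z\neq0$. Choose
$s_n,t_n\in zM$ as after Definition \ref{def}, and a unit vector
$\zeta\in z\Hil$. By (\ref{int}) and Theorem \ref{local} there are
central sequences $(v_n)$ and $(w_n)$ in $\U(A)$ with
$$
\|\pi(v_n)\zeta-s_n\zeta\|\to0,\qquad \|\pi(w_n)\zeta-t_n\zeta\|\to0.
$$
By (3), the vector functionals of $s_n\zeta$ and of $t_n\zeta$ on $M$
both converge in norm to that of $\zeta$. But $s_n^*s_n\zeta\to\zeta$ and
$t_n^*t_n\zeta\to\zeta$, so the contractions $p_n=s_ns_n^*$ satisfy
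$$
\lan p_ns_n\zeta,s_n\zeta\ran\to1,\qquad
\lan p_nt_n\zeta,t_n\zeta\ran\leq\|t_n\zeta\|^2-\|t_n^*t_n\zeta\|^2\to0.
$$
This contradiction proves (1).

Finally suppose that $S\neq\Ap(A)$. Then $S$ is meager. For otherwise it
would be open by Pettis' theorem (9.9 of \cite{Ke}), and hence closed as
well as dense. By the theorems of Kuratowski--Ulam and Mycielski (8.41
and 19.1 of \cite{Ke}), there is a Cantor set in $\Ap(A)$ any two
distinct points $\alpha,\beta$ of which satisfy
$\alpha\beta^{-1}\notin S$, i.e., $\pi\alpha\not\sim\pi\beta$. By Theorem
\ref{inter} each of these classes contains some $\pi\alpha'$ with
$\alpha'\in\AI(A)$.
\end{pf}

\section{Classification of representations}
For any $\pi\in\Hom(A,M)$ we define the seminorm $\|\cdot\|_{\pi}$ on
$A\odot M^{\op}$ by the formula in the introduction. It is the norm of
the representation $a\otimes y\mapsto\pi(a)y$ of $A\odot M'$ on $\Hil$.
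By the uniqueness of the standard form, an isomorphism $\theta$ of $M$
onto another von Neumann algebra satisfies
\begin{equation}\label{nat}
\|(\id\otimes\theta)(w)\|_{\theta\pi}=\|w\|_{\pi},\ \ w\in A\odot M^{\op}.
\end{equation}

The following lemma rests on the relation between weak containment of
correspondences and approximation of completely positive maps, due to
Anantharaman-Delaroche and Havet \cite{AH}. We include a proof.

\begin{lem}\label{norm}
Let $\pi,\rho\in\Hom(A,M)$. If $\rho\prec\pi$, then
$\|\cdot\|_{\rho}\leq\|\cdot\|_{\pi}$. The converse holds if $\pi$ is
stable.
\end{lem}
\begin{pf}
If $x_n^*\pi(\cdot)x_n\to\rho$ and $y_i\in M'$, then
$x_n^*(\sum_i\pi(a_i)y_i)x_n$ converges weakly to $\sum_i\rho(a_i)y_i$.
This gives the first statement.

Assume that $\|\cdot\|_{\rho}\leq\|\cdot\|_{\pi}$. Then
$\pi(a)y\mapsto\lan\rho(a)y\xi,\xi\ran$ defines a state of the \cstar\
generated by $\pi(A)$ and $M'$. It is a weak$^*$ limit of convex
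combinations of vector states. Thus there are unit vectors
$\eta_\lambda\in\Hil\otimes\C^{k_\lambda}$ with
\begin{equation}\label{vec}
\lan(\pi(a)y\otimes1)\eta_\lambda,\eta_\lambda\ran\to
\lan\rho(a)y\xi,\xi\ran,\ \ a\in A,\ y\in M'.
\end{equation}
Let $\varphi_\lambda$ and $\varphi$ be the normal states of $M'$ defined
by $\eta_\lambda$ and $\xi$. Then $\varphi_\lambda\to\varphi$ weakly in
the predual of $M'$. After taking convex combinations we may assume that
$\|\varphi_\lambda-\varphi\|\to0$, while (\ref{vec}) still holds.

Let $\xi_\lambda$ be the vector in the positive cone which represents
$\varphi_\lambda$. By 2.10 of \cite{Haa} we have
$\|\xi_\lambda-\xi\|^2\leq\|\varphi_\lambda-\varphi\|$. Define a partial
isometry $x_\lambda$ from $\Hil$ to $\Hil\otimes\C^{k_\lambda}$ by
$$
x_\lambda y\xi_\lambda=(y\otimes1)\eta_\lambda,\ \ y\in M',
$$
and by zero on $(M'\xi_\lambda)^{\perp}$. It intertwines the actions of
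$M'$, so it is a column over $M$, and
$\|x_\lambda\xi-\eta_\lambda\|\to0$. For $y_1,y_2\in M'$ it follows from
(\ref{vec}) that
\begin{eqnarray*}
\lan x_\lambda^*(\pi(a)\otimes1)x_\lambda y_1\xi,y_2\xi\ran
&=&\lan(\pi(a)y_2^*y_1\otimes1)x_\lambda\xi,x_\lambda\xi\ran\\
&\to&\lan\rho(a)y_1\xi,y_2\xi\ran.
\end{eqnarray*}
Since $M'\xi$ is dense, $\rho$ is a pointwise $\sigma$-weak limit of
compressions of the homomorphisms $\pi^{\oplus k_\lambda}$. If $\pi$ is
stable, then $\pi^{\oplus k_\lambda}\prec\pi$, and so $\rho\prec\pi$.
\end{pf}

\begin{theo}\label{main}
Let $A$ be a separable \cstar\ and let $\pi_1,\pi_2$ be representations
of $A$ on separable Hilbert spaces. The following are equivalent:
\begin{enumerate}
\item $\pi_1\alpha\sim\pi_2$ for some $\alpha\in\AI(A)$.
\item $\pi_1\alpha\sim\pi_2$ for some $\alpha\in\Ap(A)$.
\item $\pi_1^r\sim\pi_2^r$, and there is an isomorphism $\theta$ of
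$N=\pi_1^s(A)''$ onto $\pi_2^s(A)''$ such that
$$
\|(\id\otimes\theta)(w)\|_{\pi_2^s}=\|w\|_{\pi_1^s},\ \ w\in A\odot N^{\op}.
$$
\end{enumerate}
Moreover, for any $\theta$ as in (3), the automorphism in (1) can be
chosen so that $\pi_2^s=\Ad\,u\circ\theta\circ\pi_1^s\circ\alpha$ for a
unitary $u\in\pi_2^s(A)''$.
\end{theo}
\begin{pf}
Clearly (1) implies (2). Suppose (2). Identifying the generated algebras
by the quasi-equivalence, we may assume that $\pi_1,\pi_2\in\Hom(A,M)$
are generating and that $\pi_2=\pi_1\alpha$. Then $\pi_1\approx\pi_2$ by
Lemma \ref{orbit}, and the same is true of all central summands. Hence
the stable parts are cut out by the same central projection, and they
have the same seminorm by Lemma \ref{norm}. By Theorem \ref{dich} we have
$\pi_2^r=\pi_1^r\alpha\sim\pi_1^r$. Thus (3) holds.

Suppose (3), and let $\theta_0$ be the isomorphism with
$\theta_0\pi_1^r=\pi_2^r$. By (\ref{nat}) the stable homomorphisms
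$\theta\pi_1^s$ and $\pi_2^s$ have the same seminorm, so
$\theta\pi_1^s\approx\pi_2^s$ by Lemma \ref{norm}. Therefore
$(\theta_0\oplus\theta)\pi_1\approx\pi_2$, and both are generating
homomorphisms into $\pi_2(A)''$. Theorem \ref{inter} now gives (1) and
the last statement.
\end{pf}

The same arguments tell us which automorphisms of $\pi(A)''$ come from
$A$.

\begin{cor}\label{lift}
Let $\pi\in\Hom(A,M)$ be generating. Let $G$ be the group of those
$\theta\in\Aut(M)$ which satisfy $\theta\pi=\Ad\,u\circ\pi\circ\alpha$
for some $u\in\U(M)$ and $\alpha\in\AI(A)$. Then $G\supset\Ap(M)$, with
equality if $\pi$ is rigid. If $\pi$ is stable, then $\theta\in G$ if and
only if $\id\otimes\theta$ preserves $\|\cdot\|_{\pi}$.
\end{cor}
\begin{pf}
By Theorem \ref{inter}, $\theta\in G$ if and only if
$\theta\pi\approx\pi$. If $\theta\in\Ap(M)$, then $\theta\pi\prec\pi$ and
$\theta^{-1}\pi\prec\pi$, so $\theta\in G$. If $\pi$ is rigid, the
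reverse inclusion follows from Theorem \ref{dich}. The stable case
follows from Lemma \ref{norm} and (\ref{nat}).
\end{pf}

\begin{rem}
Let $\om_1,\om_2$ be factor states whose GNS representations satisfy the
conditions of Theorem \ref{main}. If they are pure, Kadison's
transitivity gives an $\alpha\in\AI(A)$ with $\om_1\alpha=\om_2$. If they
are of type III$_1$, then for each $\eps>0$ there is an $\alpha\in\AI(A)$
with $\|\om_1\alpha-\om_2\|<\eps$. This follows from Kaplansky's theorem
and the theorem of Connes and St\o rmer \cite{CS}, which says that any
two normal states of such a factor are approximately unitarily conjugate
in norm.
\end{rem}

\section{Injective factors}
Let $M$ be a factor. The product map $M\odot M'\to\B(\Hil)$ is
one-to-one, so the norm it defines dominates the minimal tensor norm. The
two norms are equal if and only if $M$ is injective \cite{EL,Co2}. Hence
for an injective factor the seminorm $\|\cdot\|_{\pi}$ depends only on
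the kernel of $\pi\in\Hom(A,M)$.

A factor representation $\pi$ is {\em traceable} if $\pi(A)$ contains a
non-zero positive element whose support projection is finite in
$\pi(A)''$. For an irreducible representation this means that $\pi(A)$
contains the compact operators. The excision argument in the next proof
is of the kind used for the uniqueness theorems of \cite{CGNN}.

\begin{prop}\label{trace}
A traceable factor representation is rigid. A rigid factor representation
which generates an injective factor is traceable.
\end{prop}
\begin{pf}
Let $M=\pi(A)''$. If $\pi$ is traceable, then $M$ has a faithful normal
semifinite trace $\tau$, and $0<\tau(b)<\infty$ for some positive
$b\in\pi(A)$. If $\pi$ were stable, there would be contractive rows $x_n$
with $x_n^*bx_n\to b\oplus b$. By lower semicontinuity we would get
\begin{equation}\label{lsc}
2\tau(b)\leq\liminf_n\,(\tau\otimes\Tr)(x_n^*bx_n)\leq\tau(b),
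\end{equation}
which is impossible.

Now suppose that $M$ is injective and $\pi$ is not traceable; then $M$ is
infinite. Passing to a quotient, we assume that $\pi$ is faithful. Then
$A$ is separable and prime, so it has a faithful irreducible
representation $\sigma$ on a separable space $\K$. Write
$M=\B(\K)\otimes M_0$ with $M_0\cong M$, and let $\rho=\sigma\otimes1$.
Since $1\otimes M_0$ contains two isometries with orthogonal ranges,
$\rho$ is stable. Since $\pi$ and $\rho$ are both faithful, they have the
same seminorm, and Lemma \ref{norm} gives $\pi\prec\rho$. It remains to
show that $\rho\prec\pi$, for then $\pi$ is stable.

Let $\Omega\in\K$ be a unit vector and $\om$ the corresponding pure
state. Choose an orthonormal basis of $\K$ of the form
$(\sigma(b_i)\Omega)$, and let $e_{ij}\in\B(\K)\otimes1$ be its matrix
units. Fix $m\leq\dim\K$, a finite set $\F\subset A$ containing $1$, and
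$\delta\in(0,1)$. By the excision theorem \cite{AAP} there is a positive
$e\in A$ of norm one such that $\|e(c-\om(c))e\|<\delta$ for all
$c=b_i^*ab_j$ with $a\in\F$ and $i,j\leq m$.

The spectral projection $p$ of $\pi(e)$ for $(1-\delta,1]$ is the support
of a non-zero positive element of $\pi(A)$, so it is infinite. Hence
there is a $v\in M$ with $v^*v=e_{11}$ and $vv^*\leq p$. For $c$ as above
we have
$$
\|v^*\pi(c)v-\om(c)e_{11}\|\leq\delta+4\delta\|c\|.
$$
Put $x=\sum_{i\leq m}\pi(b_i)ve_{1i}$ and $p_m=\sum_{i\leq m}e_{ii}$. As
$\delta\to0$, the element $x^*\pi(a)x$ converges in norm to
$$
\sum_{i,j\leq m}\om(b_i^*ab_j)e_{ij}=p_m\rho(a)p_m,\ \ a\in\F.
$$
Taking $a=1$ shows that $\|x\|\to1$, so we may normalize $x$. Since
$p_m\nearrow1$, we obtain $\rho\prec\pi$.
\end{pf}

Together with Theorem \ref{main} this gives:

\begin{cor}\label{inj}
Let $\pi_1,\pi_2$ be disjoint factor representations of a separable
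\cstar\ $A$ which generate injective factors. Then
$\pi_1\alpha\sim\pi_2$ for some $\alpha\in\AI(A)$ if and only if neither
of them is traceable, $\ker\pi_1=\ker\pi_2$, and
$\pi_1(A)''\cong\pi_2(A)''$.
\end{cor}

This contains the results of \cite{Pow,KOS,FKK2,GN} quoted in the
introduction.

\section{Non-injective factors}
We begin with a general source of stable representations. Let $M$ be
properly infinite, and fix isometries $v_j\in M$ with
$\sum_{j=1}^{\infty}v_jv_j^*=1$. For a sequence $(\rho_j)$ of
homomorphisms into $M$, put $\bigoplus_j\rho_j=\sum_jv_j\rho_j(\cdot)v_j^*$.
Each $\rho_j$ is a compression of this sum. If $\varphi$ is stable and
$\rho_j\prec\varphi$ for all $j$, then $\bigoplus_j\rho_j\prec\varphi$,
as one sees from the finite partial sums.

\begin{lem}\label{gen}
Let $M$ be properly infinite, let $D$ be a separable unital \cstar, and
let $\varphi\in\Hom(D,M)$ be stable. Let $A$ be the full unital free
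product of $D$ and $C^*({\bf F}_{\infty})$, and let
$$
X=\{\rho\in\Hom(A,M)\ |\ \rho|_D\prec\varphi\}.
$$
Then all $\pi$ in a dense $G_\delta$ subset of $X$ are generating and
stable, and satisfy $\rho\prec\pi$ for every $\rho\in X$.
\end{lem}
\begin{pf}
The set $X$ is closed, and invariant under unitary conjugation and
countable sums. The sum of a dense sequence in $X$ has a dense unitary
orbit, by Lemma \ref{orbit}. Hence the points with a dense orbit form a
dense $G_\delta$ set. Any such $\pi$ is stable, since
$\pi\oplus\pi\prec\bigoplus_j\pi\prec\pi$.

Moreover $X$ is the product of the orbit closure of $\varphi$ and
$\U(M)^{\N}$, where the second coordinate lists the images of the free
generators. The sequences which are dense in $\U(M)$ form a dense
$G_\delta$ subset of $\U(M)^{\N}$, and they give generating
homomorphisms.
\end{pf}

Taking $D=\C$, we see that every properly infinite $M$ is generated by a
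stable representation $\pi$ of $A=C^*({\bf F}_{\infty})$ whose unitary
orbit is dense in $\Hom(A,M)$. Any two of these are related as in Theorem
\ref{inter}. Since $\theta\pi$ also has a dense orbit, every
$\theta\in\Aut(M)$ belongs to the group $G$ of Corollary \ref{lift}.

Next we show that the seminorm cannot be replaced by the kernel for any
non-injective properly infinite factor.

\begin{theo}\label{char}
For a properly infinite factor $M$ with separable predual the following
are equivalent:
\begin{enumerate}
\item $M$ is injective.
\item If $A$ is a separable \cstar\ and $\pi_1,\pi_2$ are stable
representations of $A$ with the same kernel which generate factors
isomorphic to $M$, then $\pi_1\alpha\sim\pi_2$ for some
$\alpha\in\Ap(A)$.
\end{enumerate}
\end{theo}
\begin{pf}
That (1) implies (2) follows from Theorem \ref{main} and the first
paragraph of Section 6.

For a homomorphism $\pi$ of a \cstar\ $D$ into $M$, define a seminorm on
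$D\odot D^{\op}$ by
$$
\nu_{\pi}\Big(\sum_ia_i\otimes b_i\Big)=\Big\|\sum_i\pi(a_i)J\pi(b_i)^*J\Big\|.
$$
It does not change when $\pi$ is composed with an automorphism of $M$.
Since multiplication is strongly continuous on bounded sets, Lemma
\ref{orbit} shows that $\rho\prec\pi$ implies $\nu_{\rho}\leq\nu_{\pi}$.
Consequently, for generating homomorphisms, $\pi_1\alpha\sim\pi_2$ with
$\alpha$ approximately inner implies that $\nu_{\pi_1}=\nu_{\pi_2}$.

Suppose that $M$ is not injective. Then there are a separable unital
$C^*$-subalgebra $D\subset M$, with inclusion map $\iota$, and a
$w\in D\odot D^{\op}$ such that $\nu_{\iota}(w)>\|w\|_{\min}$. Let $A$ be
as in Lemma \ref{gen}, and let $\sigma$ be a faithful representation of
$A$ on a separable space $\K$. Write $M=\B(\K)\otimes M_0$ with
$M_0\cong M$, and put $\rho=\sigma\otimes1$.

The homomorphism $\varphi_2=\rho|_D$ is stable. Its range lies in a type
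I subfactor of $M$, so $\nu_{\varphi_2}(w)=\|w\|_{\min}$. Let $\varphi_1$
be the sum of infinitely many copies of $\iota$ and infinitely many
copies of $\varphi_2$; it is stable too. Choose $\pi_i$ for $\varphi_i$
by Lemma \ref{gen}. Then $\pi_1$ and $\pi_2$ are generating and stable,
and they are faithful because $\rho\prec\pi_i$. Since $\iota$ extends to
a homomorphism of $A$ and $\iota\prec\varphi_1$, we have
$\iota\prec\pi_1|_D$. Also $\pi_2|_D\prec\varphi_2$. Hence
$$
\nu_{\pi_2}(w)\leq\|w\|_{\min}<\nu_{\iota}(w)\leq\nu_{\pi_1}(w),
$$
and (2) fails.
\end{pf}

Outside the injective case, rigidity is no longer the same as
traceability. As a result the type III theorem of \cite{GN} does not
extend to all simple \cstars.

\begin{prop}\label{rigid3}
There is a simple separable unital \cstar\ with two disjoint rigid
representations which generate the same type III factor.
\end{prop}
\begin{pf}
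Let $N$ be a full factor of type III with separable predual \cite{Co1},
in standard form on $\K$. By Marrakchi's theorem \cite{Ma}, the \cstar\
generated by $N$ and $N'$ contains the compact operators. Let $e$ be a
projection of rank one on $\K$. Then $e\in C^*(D,N')$ for some separable
unital $C^*$-subalgebra $D$ of $N$. Since $N$ is a simple \cstar, we may
enlarge $D$ so that it is weakly dense and simple \cite{Bl}.

Let $B$ be a simple unital infinite-dimensional AF algebra with two
extreme traces $\tau_1\neq\tau_2$. Then $A=D\otimes B$ is simple. The
representations $\pi_i=\id\otimes\pi_{\tau_i}$ are disjoint, since their
restrictions to $B$ are, and each generates $N\otimes R$, where $R$ is
the hyperfinite II$_1$ factor.

Suppose that $x_n^*\pi_i(\cdot)x_n\to\pi_i\oplus\pi_i$ for contractive
rows $x_n$ over $N\otimes R$. Their entries commute with $N'\otimes1$.
Hence $x_n^*bx_n\to b\oplus b$ for every $b\in C^*(D,N')\otimes1$, and in
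particular for $b=e\otimes1$. All these operators are matrices over the
semifinite factor $\B(\K)\otimes R$, in which $b$ has trace one. So
(\ref{lsc}) gives a contradiction, and $\pi_i$ is rigid.
\end{pf}

Finally, one stable representation produces many others. For type I
factors $M$ the next result is essentially the theorem of Glimm
\cite{Gl} and Mar\'echal \cite{Mar}.

\begin{prop}\label{tensor}
Let $\pi\in\Hom(A,M)$ be generating and stable, and let $P$ be an
injective factor with separable predual. Then there is a generating
$\rho\in\Hom(A,M\otimes P)$ with $\rho\approx\pi\otimes1$. In particular
$\rho$ is stable.
\end{prop}
\begin{pf}
Put $\tilde{\pi}=\pi\otimes1$, and let $X$ be the closure of its unitary
orbit. The set of $\rho\in X$ with $\tilde{\pi}\prec\rho$ is a dense
$G_\delta$. For a contraction $y\in M\otimes P$, a unit vector $\zeta$
and $\eps>0$, let $O(y,\zeta,\eps)$ be the open set of $\rho\in X$ such
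that $\|(\rho(a)-y)\zeta\|<\eps$ for some contraction $a\in A$. It
suffices to prove that these sets are dense. For then we may take $\zeta$
separating, let $y$ and $\eps$ run through countable dense sets, and
apply Baire's theorem. Since unitary conjugation permutes these sets, we
only have to show that $\tilde{\pi}$ lies in the closure of each of them.

The factor $P$ is generated by an increasing sequence of unital matrix
subalgebras \cite{Co2,EW}. By Kaplansky's theorem we may assume that
$y\in M\otimes M_r$, where $M_r\subset P$ is one of them, with matrix
units $e_{ij}$. Choose contractive rows $x_n=(s_{n1},\ldots,s_{nr})$ over
$M$ with $x_n^*\pi(\cdot)x_n\to\pi^{\oplus r}$. The contractions
$Y_n=\sum_js_{nj}\otimes e_{1j}$ satisfy
$Y_n^*\tilde{\pi}(\cdot)Y_n\to\tilde{\pi}$. By Lemma \ref{orbit} there
are unitaries $u_n$ with $u_n-Y_n\to0$ strongly and
$\Ad\,u_n^*\,\tilde{\pi}\to\tilde{\pi}$.

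The contractions $c_n=x_nyx_n^*\in M$ satisfy
$(c_n\otimes1)Y_n=Y_nyY_n^*Y_n$, and $Y_n^*Y_n\to1$ strongly. Hence
$\|(c_n\otimes1)u_n\zeta-u_ny\zeta\|\to0$. Choose contractions $a_n\in A$
with $\|(\tilde{\pi}(a_n)-c_n\otimes1)u_n\zeta\|<1/n$. Then
$\|(u_n^*\tilde{\pi}(a_n)u_n-y)\zeta\|\to0$, so
$\Ad\,u_n^*\,\tilde{\pi}\in O(y,\zeta,\eps)$ for large $n$.
\end{pf}

\begin{rem}
If $A\cong A\otimes\mathcal{O}_{\infty}$, then $A$ has central sequences
of isometries with orthogonal ranges, so all its representations are
stable. For such an $A$, nuclear or not, the pair consisting of
$\pi(A)''$ and $\|\cdot\|_{\pi}$ is by itself a complete invariant.

Theorem \ref{char} characterizes injectivity by letting $A$ vary. We do
not know whether there is a single non-nuclear simple separable \cstar\
for which any two properly infinite factor representations with
isomorphic factors lie in one orbit.
\end{rem}

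\medskip
\end{document}
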